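\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bigo}{\mathcal{O}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Cov}{\operatorname{Cov}}

\title{Selection Beyond the Bent--John Bound,\\ for All Quantiles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  Bent and John proved in 1985 that selecting the $k$th largest of $n$ keys
  requires about $n+\lg\binom{n}{k}$ comparisons in the worst case.
  To our knowledge, for $k$ proportional to $n$ this bound has been improved
  only around the median.
  We show that, for all $k\le n/2$, any deterministic algorithm needs
  $n+\lg\binom{n}{k}+\frac{3}{10}k-\bigo(k^{3/4}\log n)$ comparisons, and that
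  $\frac{3}{10}$ can be replaced by $\frac25$ when $k\le n/33$.
  Hence the Bent--John bound is not asymptotically tight for any fixed quantile.
  The result improves on the best previous lower bounds for all ranks from
  $\omega(\log^4 n)$ to $0.42\,n$, and it also holds for finding the set of the
  $k$ largest keys.
\end{abstract}

\section{Introduction}
\label{sec:introduction}

Selecting the $k$th largest of $n$ distinct keys is one of the oldest problems
of the comparison model~\cite{Knu98,Pat96}. Let $V_k(n)$ be the number of
comparisons that the best deterministic algorithm performs on its worst input.
By symmetry we assume $1\le k\le n/2$.

There are two reasons why selection is costly. The algorithm must
\emph{certify} the position of every key relative to the answer, which takes
$n-1$ comparisons. The outcomes of its comparisons must also \emph{encode} the
set of the $k$ largest keys, which takes $\lg\binom{n}{k}$
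bits.\footnote{We write $\lg x=\log_2x$, and measure all entropies in bits.}
Bent and John~\cite{BJ85} showed that the two costs add up, save for
lower-order terms. The comparisons inside either side of the answer build the
certificate, and those between the two sides pay for the encoding.

It is natural to ask whether this sum is the whole cost. For the median it is
not~\cite{DZ01,QS26}, and by padding the same holds for nearby ranks. For the
other quantiles, such as the quartiles or the deciles, the question has to our
knowledge remained open. Small quantiles are the most plausible candidates for
tightness, because there the known upper bound approaches that of Bent and
John~\cite{DZ96}.

We show that there is always a third cost, of $\Omega(k)$ comparisons, as soon
as $k=\omega(\log^4n)$. The intuition is as follows. A comparison is
informative when the sides of its two keys are uncertain. Once a key has lost a
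comparison, part of its uncertainty is inherited from the key that beat it.
When the algorithm compares it again, it risks certifying a key that was already
certified. We measure this risk with a potential that combines the entropy of a
hidden labeling with a weight for each key. A correlation inequality then
reduces the analysis of a comparison to a few quadratic inequalities on a single
key, which can be checked by hand.

Section~\ref{sec:technique} proves the general bound, and
Section~\ref{sec:applications} applies it to quantiles, to small ranks and to
partitioning. We do not improve the best lower bound known for the median
itself~\cite{QS26}.

\section{Previous Work}
\label{sec:previous}

\begin{definition}
  The \emph{binary entropy} of $p\in[0,1]$ is
  $h(p)=p\lg\frac1p+(1-p)\lg\frac1{1-p}$. For $d\in[-1,1]$ we write
  \[
    \kappa(d)\;=\;1-h\Bigl(\frac{1+d}{2}\Bigr)
    \;=\;\frac{1}{\ln2}\sum_{i\ge1}\frac{d^{2i}}{2i(2i-1)}
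    \;\ge\;0.72\,d^2+0.12\,d^4 .
  \]
\end{definition}

We use the standard facts that $\lg\binom nk\le n\,h(k/n)$, and that
$h(p)\le p\lg\frac1\theta+(1-p)\lg\frac1{1-\theta}$ for any $0<\theta<1$.
Taking $\theta=1/n$ gives
\begin{equation}
  h(p)\;\le\;p\lg n+2/n \qquad (n\ge2).
  \label{eq:hsmall}
\end{equation}

\paragraph{\bf Selection of Arbitrary Ranks}
Blum \emph{et al.}~\cite{BFPRT73} proved that $V_k(n)=\bigo(n)$.
Kirkpatrick~\cite{Kir81} gave general lower bounds by adversary arguments, and
Fussenegger and Gabow~\cite{FG79} by counting the leaves of a decision tree.
Bent and John~\cite{BJ85} (see also John~\cite{Joh88}) refined the counting to
obtain
\[
  V_k(n)\;\ge\;n+\lg\binom nk-\bigo\bigl(\sqrt{k\log n}+\log n\bigr),
\]
which is $(1+h(\alpha))n-o(n)$ for $k=\alpha n$. Dor and Zwick~\cite{DZ96} gave
an algorithm using $(1+(1+\varepsilon_\alpha)h(\alpha))n+o(n)$ comparisons,
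where $\varepsilon_\alpha\to0$ as $\alpha\to0$. Tang and Sun~\cite{TS26} recently
improved the lower bound when $k$ is fixed and $n$ is large enough in terms of
$k$. Pugh~\cite{Pug26} reviews the general formulas and tabulates bounds for
$n\le32$.

\paragraph{\bf Selection of the Median}
The upper bound for the median was reduced to $3n+o(n)$ by Sch\"onhage
\emph{et al.}~\cite{SPP76}, and to $2.95n+o(n)$ by Dor and Zwick~\cite{DZ99}.
Dor \emph{et al.}~\cite{DHUZ01} recast the argument of Bent and John in terms of
a weight function, and Dor and Zwick~\cite{DZ01} then raised the lower bound
from $2n-o(n)$ to $(2+\varepsilon)n$ for a small $\varepsilon>0$.

The best current bounds, $2.32n$ and $2.8752n+\bigo(1)$, are due to Qin and
Sun~\cite{QS26}, with computer-assisted proofs. Since $V_k(n)\ge V_k(n-1)+1$
\cite[Ex.~5.3.3--3]{Knu98}, their lower bound implies
$V_k(n)\ge n+2.64k-\bigo(1)$. This exceeds the Bent--John bound only when
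$k>0.35n$.

We borrow two ideas from these works. Our adversary, which fixes the sides of
the keys and breaks ties in both ways, is a probabilistic reading of that of
Bent and John. Tracking the entropy of a log-supermodular distribution on
monotone labelings, so as to exploit positive correlation, is the idea behind
the lower bound of Qin and Sun. They maximize a penalized entropy over such
distributions. We follow a single posterior distribution instead, and account
separately for the certificate, which is the dominant cost when $k/n$ is small.

\paragraph{\bf Correlation Inequalities}
We need the inequality of Fortuin, Kasteleyn and Ginibre~\cite{FKG71}. Let $\mu$
be a probability distribution on a finite distributive lattice, such that
$\mu(X\wedge X')\mu(X\vee X')\ge\mu(X)\mu(X')$ for all $X,X'$. Then any two
nondecreasing real functions on the lattice have nonnegative covariance
under~$\mu$.

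\section{Lower Bound Technique}
\label{sec:technique}

We first describe a randomized adversary and classify the comparisons made
against it. We then assign weights to the keys, and bound the effect of one
comparison on a potential. Finally, we add up these effects over an execution.

We assume, without loss of generality, that the algorithm only compares keys
that are incomparable in the partial order found so far. Either answer is then
legal, so any sequence of answers is an execution on some input. The larger key
of a comparison is said to \emph{win} it, and to \emph{beat} the other key.

\subsection{Hidden Labels}
\label{sec:labels}

For $j\in\mathbb{Z}$, let $t_j=1/(1+2^j)$. Note that
\begin{equation}
  t_{-j}=1-t_j,\qquad
  \frac{1+t_j}{2}\,t_{j-1}=t_j,\qquad
  \Bigl(1-\frac{t_j}{2}\Bigr)t_{j+1}=\frac{t_j}{2}.
  \label{eq:t}
\end{equation}

Each key $x$ has a public integer \emph{score} $j_x$, whose initial value is
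fixed in \S\ref{sec:total}. At the start, the adversary draws independent secret
\emph{labels} $X_x\in\{0,1\}$, with $\Pr[X_x=1]=t_{j_x}$. The labels never
change. Given an integer parameter $K\ge2$, the adversary follows three rules.

\begin{enumerate}
\item A comparison is \emph{ordinary} if neither key is retired (see rule~2).
  If the labels differ, the key labeled $1$ wins. Otherwise a fair coin
  designates the winner. The score of the loser increases by $1$, and that of
  the winner decreases by $1$.
\item When a key reaches $K$ ordinary wins or $K$ ordinary losses, its label is
  \emph{announced}, unless it already was. The key \emph{retires} if it has $K$
  ordinary wins and label $1$, or $K$ ordinary losses and label $0$.
\item Any other comparison is \emph{special}. Take its retired key, or the one
  of smaller index if both are retired. That key wins if its label is $1$, and
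  loses otherwise. No score changes.
\end{enumerate}

The labeling thus remains \emph{monotone}: no key labeled $0$ ever beats a key
labeled $1$. The \emph{history} is the sequence of answers and announcements
made so far.

\begin{definition}
  The \emph{state} $s_x$ of a key $x$ is $0$ if $x$ has lost to a key labeled
  $0$, it is $1$ if $x$ has beaten a key labeled $1$, and it is $*$ otherwise.
  An ordinary comparison is a \emph{split} if the two labels differ, and a
  \emph{tie} otherwise. A tie is \emph{wasted} if its loser was already in state
  $0$, or its winner was already in state $1$, and then we \emph{blame} that
  key. The other ties are \emph{useful}.
\end{definition}

By monotonicity, a key in state $0$ or $1$ has that label. Hence states are well
defined, and exactly one key is blamed for each wasted tie.

For example, let $x$ lose to $y$ in the first comparison of both, with initial
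scores $0$. Then $(X_x,X_y)$ is $(0,0)$, $(0,1)$ or $(1,1)$ with probabilities
$\frac14$, $\frac12$ and $\frac14$, so $x$ is in state $0$ with probability
$\frac14$. A comparison between two such losers is wasted with probability
$\frac3{16}$.

\begin{lemma}
  \label{lem:posterior}
  Conditionally on any history, the following hold.
  \begin{enumerate}
  \item[(a)] If $x$ is not announced, then
    $\Pr[X_x=1\mid\text{all other labels}]=m(s_x)$, where $m(0)=0$,
    $m(*)=t_{j_x}$ and $m(1)=1$.
  \item[(b)] If $\phi(0)\le\phi(*)\le\phi(1)$, then $\Cov(\phi(s_x),X_y)\ge0$
    for all keys $x$ and $y$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Let $\mathcal{L}$ be the set of monotone labelings that agree with the
  announcements. We claim that the conditional distribution of $X$ is supported
  on $\mathcal{L}$, and is proportional there to $\prod_x2^{-j_xX_x}$. This
  holds initially. The probability that $y$ beats $x$ in an ordinary comparison
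  is $0$ if $X_x>X_y$, and $\frac12\cdot2^{X_y-X_x}$ otherwise, which matches
  the update of the scores. An announcement only restricts $\mathcal{L}$. The
  answer to a special comparison is determined by the history, and does not
  change $\mathcal{L}$. This proves the claim, and (a) follows.

  The set $\mathcal{L}$ is closed under coordinatewise minimum and maximum, and
  the distribution satisfies the hypothesis of the FKG inequality
  (\S\ref{sec:previous}) with equality. Raising labels can only raise $s_x$ in
  the order $0<*<1$. Thus (b) follows from that inequality.
\end{proof}

\subsection{Weighted Entropy}
\label{sec:weights}

An ordinary comparison reveals, on average, no more bits about the labels than
its probability of being a split. This is what gives the term $\lg\binom nk$. To
account for the wasted ties as well, we count the entropy twice and subtract a
weight for each key.

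\begin{definition}
  \label{def:weights}
  Define
  \begin{align*}
    &U_j=0\ \ (j<0), && U_0=\tfrac16, && U_j=U_{j-1}+1-\tfrac32t_j\ \ (j\ge1),\\
    &G_0=\tfrac53,   && G_1=\tfrac73, && G_j=G_{j-1}+1-\tfrac9{10}t_j\ \ (j\ge2).
  \end{align*}
  Let $L_j=U_{-j}$ for all $j$, and $F_j=F_{-j}=t_jG_j$ for $j\ge0$.
  The \emph{weight} $w_x$ of an unannounced key of score $j$ is $L_j$, $F_j$ or
  $U_j$ when its state is $0$, $*$ or $1$, respectively. Announced keys have
  weight $0$. The \emph{potential} of a history is
  \[
    \Psi\;=\;2H(X)-\sum_x\E\,w_x ,
  \]
  where the entropy and the expectations are conditional on that history.
\end{definition}

All weights are nonnegative. For example, $F_0=\frac56$ and $F_1=\frac79$, so an
untouched key of score $0$ contributes $2-\frac56=\frac76$ to the potential.
This is more than its single bit of entropy, and the difference is the source of
our gain.

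For the rest of this subsection we condition on a history whose next step is an
ordinary comparison between $x$ and $y$. Let $Z_x$ be the increase of $w_x$
caused by this comparison, minus $1$ if $x$ is blamed for it. Any announcement
that follows counts as a separate step.

\begin{lemma}
  \label{lem:table}
  Let $x$ be unannounced, with score $j\ge0$ and state $s$, and let $t=t_j$.
  Then $\E[Z_x\mid\text{all labels but }X_x]\le e(s,X_y)$, where $e$ is given by
  the following table.
  \[
  \renewcommand{\arraystretch}{1.35}
  \begin{array}{c|cc|cc|cc}
      & \multicolumn{2}{c|}{j=0} & \multicolumn{2}{c|}{j=1}
      & \multicolumn{2}{c}{j\ge2}\\
    s & e(s,0) & e(s,1) & e(s,0) & e(s,1) & e(s,0) & e(s,1)\\ \hline
    0 & -\frac13 & -\frac16 & -\frac5{12} & 0 & -\frac5{12} & 0\\
    {*} & -\frac14 & -\frac14 & -\frac29 & -\frac29
      & -t(1-t)-\frac{t^2}{10} & -t(1-t)+\frac{t}{25}\\
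    1 & -\frac16 & -\frac13 & -\frac12 & -\frac25 & -1+\frac32t & -\frac{1-t}{2}
  \end{array}
  \]
\end{lemma}

\begin{proof}
  By Lemma~\ref{lem:posterior}(a) and rule~1, the exact expectations are
  \[
  \renewcommand{\arraystretch}{1.35}
  \begin{array}{c|c|c}
    s & X_y=0 & X_y=1\\ \hline
    0 & \frac12(L_{j-1}+L_{j+1})-L_j-\frac12 & L_{j+1}-L_j\\
    {*} & \frac{1+t}{2}F_{j-1}+\frac{1-t}{2}L_{j+1}-F_j
      & (1-\frac t2)F_{j+1}+\frac t2U_{j-1}-F_j\\
    1 & U_{j-1}-U_j & \frac12(U_{j-1}+U_{j+1})-U_j-\frac12
  \end{array}
  \]
  For instance, if $s=*$ and $X_y=1$, then $x$ wins with probability $t/2$ and
  enters state $1$. Otherwise it loses and stays in state $*$.

  For $j=0$ and $j=1$ we substitute $U_0=\frac16$, $U_1=\frac23$,
  $U_2=\frac{41}{30}$, $F_0=\frac56$, $F_1=\frac79$ and $F_2=\frac{473}{750}$.
  All the entries hold with equality, except $e(*,1)$ for $j=1$, where the exact
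  value is $-\frac{101}{450}<-\frac29$.

  Now let $j\ge2$, so that $L_{j-1}=L_j=L_{j+1}=0$. For $s=0$ the exact values
  are $-\frac12$ and $0$. For $s=1$ they are $-1+\frac32t$ and
  $-\frac12+\frac34(t-t_{j+1})$, and the latter is at most $-\frac{1-t}2$ because
  $t_{j+1}\ge t/2$. For $s=*$ and $X_y=0$, Eq.~\eqref{eq:t} gives
  $t(G_{j-1}-G_j)=e(*,0)$. For $s=*$ and $X_y=1$, Eq.~\eqref{eq:t} and
  $G_j-U_j=\frac53+\frac35\sum_{i=2}^jt_i$ give
  \[
    t\Bigl(\frac{G_{j+1}+U_{j-1}}{2}-G_j\Bigr)
    =-t(1-t)+t\Bigl(\frac16-\frac t4-\frac{9}{20}t_{j+1}
       -\frac3{10}\sum_{i=2}^jt_i\Bigr).
  \]
  As $t\ge\frac45\,2^{-j}$ and $t_{j+1}\ge t/2$, we have
  $\frac t4+\frac9{20}t_{j+1}\ge\frac3{10}2^{-j}\ge\frac3{10}\sum_{i>j}t_i$.
  Adding the terms up to $i=13$ shows that
  \begin{equation}
    \sum_{i\ge2}t_i>0.431 .
    \label{eq:sum}
  \end{equation}
  So the last parenthesis is at most $\frac16-0.1293<\frac1{25}$.
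\end{proof}

The next lemma is the core of the argument. It bounds the contribution of $x$
without reference to the score or the state of its opponent.

\begin{lemma}
  \label{lem:onekey}
  Let $p=\E X_x$, $r=\E X_y$, $d=r-p$ and $C=\Cov(X_x,X_y)$. Then
  \[
    p(1-p)-C+\E Z_x\;\le\;\kappa(d)-d^2/2 .
  \]
\end{lemma}

\begin{proof}
  The right-hand side is at least $0.22d^2+0.12d^4$. If $x$ is announced, then
  $p(1-p)=C=0$ and $Z_x\le0$, and we are done. Otherwise we may assume that its
  score is $j\ge0$. Ind eed, reversing the order, complementing the labels and
  negating the scores preserves the rules, the weights and both sides of the
  inequality. Let $t=t_j$.

  \medskip\noindent\emph{Removing the correlation.}
  Let $\phi(s)=m(s)-e(s,1)+e(s,0)$. The triple $(\phi(0),\phi(*),\phi(1))$ is
  \[
    \bigl(-\tfrac16,\tfrac12,\tfrac76\bigr),\qquad
    \bigl(-\tfrac5{12},\tfrac13,\tfrac9{10}\bigr),\qquad
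    \bigl(-\tfrac5{12},\;t-\tfrac t{25}-\tfrac{t^2}{10},\;\tfrac12+t\bigr)
  \]
  for $j=0$, $j=1$ and $j\ge2$, respectively. It is increasing in each case.
  By Lemma~\ref{lem:posterior}(a), $C=\Cov(m(s_x),X_y)$. Writing
  $\bar e(s)=(1-r)\,e(s,0)+r\,e(s,1)$, Lemmas~\ref{lem:table}
  and~\ref{lem:posterior}(b) yield
  \[
    \E Z_x-C\;\le\;\E\,\bar e(s_x)-\Cov(\phi(s_x),X_y)\;\le\;\E\,\bar e(s_x).
  \]
  Let $\ell$, $f$ and $u$ be the probabilities of the states $0$, $*$ and $1$,
  so that $p=ft+u$. It remains to show that
  \begin{equation}
    \Gamma\;:=\;p(1-p)+\ell\,\bar e(0)+f\,\bar e(*)+u\,\bar e(1)
    \;\le\;0.22d^2+0.12d^4 .
    \label{eq:gamma}
  \end{equation}

  Let $\xi=p-t$ and $\rho=r-t$, so that $d=\rho-\xi$. Since
  $p(1-p)=\E(X_x-t)^2-\xi^2$, we have $\Gamma=\ell A_0+fA_*+uA_1-\xi^2$, where
  \[
    A_0=t^2+\bar e(0),\qquad A_*=t(1-t)+\bar e(*),\qquad A_1=(1-t)^2+\bar e(1).
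  \]
  We will use the following inequality, valid whenever $|\eta|\le\frac12$:
  \begin{equation}
    \eta\,\xi\rho+0.0225\rho^2-\xi^2\;\le\;0.22(\rho-\xi)^2 .
    \label{eq:quad}
  \end{equation}
  It holds because the difference is the quadratic form
  $1.22\xi^2-(0.44+\eta)\xi\rho+0.1975\rho^2$, and
  $0.94^2<4\cdot1.22\cdot0.1975$.

  \medskip\noindent\emph{Score zero.}
  Here $A_0=\rho/6$, $A_*=0$, $A_1=-\rho/6$ and $\xi=(u-\ell)/2$. Thus
  $\Gamma=-\xi\rho/3-\xi^2$, and Eq.~\eqref{eq:quad} implies
  Eq.~\eqref{eq:gamma}.

  \medskip\noindent\emph{Positive scores.}
  Here $t\le\frac13$, and we have
  \begin{equation}
    A_0\le\frac{t^2}{1-t}\,\rho,\qquad
    A_1\le\Bigl(\frac12-t\Bigr)\rho,\qquad
    A_*\le0.0225\rho^2 .
    \label{eq:A}
  \end{equation}
  The first two bounds are linear in $r$, so it suffices to check them at $r=0$
  and $r=1$. The first is an equality at $r=1$, and reads
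  $t^2/(1-t)\le\frac5{12}$ at $r=0$. The second is an equality at $r=0$, and
  reads $e(1,1)\le-\frac{1-t}2$ at $r=1$. For the third, $A_*=0$ if $j=1$.
  If $j\ge2$, then $t\le\frac15$ and
  \[
    A_*=-t^2\Bigl(\frac{1-t}{10}-\frac1{25}\Bigr)
        +t\rho\Bigl(\frac1{25}+\frac t{10}\Bigr)
    \;\le\;-0.04t^2+0.06\,t|\rho|\;\le\;0.0225\rho^2 .
  \]

  For fixed $p$ and $r$, the probability vectors $(\ell,f,u)$ with $ft+u=p$ form
  a segment, on which $\Gamma$ is affine. At each endpoint some coordinate is
  zero, so three cases remain.

  If $\ell=0$, then $u=\xi/(1-t)$. Eqs.~\eqref{eq:A} and~\eqref{eq:quad}, with
  $\eta=(\frac12-t)/(1-t)$, give Eq.~\eqref{eq:gamma}.

  If $u=0$, then $\ell=-\xi/t$. The same argument applies with $\eta=-t/(1-t)$.

  If $f=0$, then $u=p$. The table shows that $e(0,0)$ and $e(1,0)$ are at most
  $-\frac5{12}$, that $e(0,1)=0$, and that $e(1,1)\le-\frac25$. Therefore
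  \begin{align*}
    \Gamma&\le p(1-p)-\tfrac5{12}(1-r)-\tfrac25pr
      \;=\;-\tfrac75p^2+\bigl(\tfrac{17}{12}-\tfrac25d\bigr)p-\tfrac5{12}(1-d)\\
    &\le-\tfrac{235}{4032}+\tfrac3{14}d+\tfrac1{35}d^2
      \;\le\;-0.058+0.215|d|+0.03d^2 ,
  \end{align*}
  where the second line maximizes over $p$. On the other hand,
  $(d^2-\frac14)^2\ge0$ gives $0.22d^2+0.12d^4\ge0.28d^2-0.0075$. The difference
  between these two bounds is $0.25d^2-0.215|d|+0.0505$, which is positive
  because $0.215^2<0.0505$.
\end{proof}

Adding the contributions of both keys shows that only splits and wasted ties can
pay for a decrease of the potential.

\begin{corollary}
  \label{cor:step}
  If an ordinary comparison is a split with probability $D$, and is wasted with
  probability $W$, then it decreases $\Psi$ by at most $D+W$ in expectation.
\end{corollary}

\begin{proof}
  Key $y$ wins with probability $(1+d)/2$, so the answer has entropy
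  $1-\kappa(d)$. Its entropy given $X$ is $1-D$. Hence $H(X)$ decreases by
  $D-\kappa(d)$ in expectation. No weight changes other than $w_x$ and $w_y$, so
  the expected total weight increases by $\E Z_x+\E Z_y+W$.

  Now $D=p(1-p)+r(1-r)+d^2-2C$. Applying Lemma~\ref{lem:onekey} to both $x$ and
  $y$ thus gives $D+\E Z_x+\E Z_y\le2\kappa(d)$. The expected decrease of $\Psi$
  is then
  \[
    2(D-\kappa(d))+\E Z_x+\E Z_y+W\;\le\;D+W. \qedhere
  \]
\end{proof}

\subsection{Total Cost}
\label{sec:total}

We prove the bound for a slightly easier task than selection, which will be
convenient for the applications.

\begin{definition}
  A \emph{$k$-selector} is a deterministic comparison algorithm that always ends
  with a key $z$ whose order relative to every other key is known, and whose rank
  from the top differs from $k$ by at most $\sqrt k$.
  We call $\Lambda:(0,\frac12]\to\mathbb{R}$ the function that is linear on each
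  interval $[t_{j+1},t_j]$, and satisfies $\Lambda(t_j)=2h(t_j)-F_j$ for all
  $j\ge0$.
\end{definition}

Any algorithm that selects the $k$th largest key is a $k$-selector, because a
key that is incomparable to another one has more than one possible rank.

\begin{theorem}
  \label{thm:main}
  For $1\le k\le n/2$, every $k$-selector on $n$ keys performs at least
  \[
    n+n\,\Lambda(k/n)-\bigo(k^{3/4}\log n)
  \]
  comparisons in the worst case. The implied constant is absolute.
\end{theorem}

\begin{proof}
  Let $T$ be the worst-case cost. We have $\Lambda\le2h$ by concavity of $h$, so
  by Eq.~\eqref{eq:hsmall} we may assume that $B:=T-n+2k=\bigo(k\log n)$.

  Write $k/n=\theta t_j+(1-\theta)t_{j+1}$, with $j\ge0$ and $0<\theta\le1$.
  We give initial score $j$ to $\lfloor\theta n\rfloor$ keys, and $j+1$ to the
  others, and we set $K=\lceil k^{1/4}\lg n\rceil+1$. All keys start in state
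  $*$, so the initial potential is $n\Lambda(k/n)-\bigo(1)$. The number $|X|$ of
  keys labeled $1$ has mean in $[k-1,k]$ and variance at most $k$.

  \medskip\noindent\emph{Exceptional keys.}
  Let $k'$ be the rank of the final key $z$. Let $\Delta$ consist of $z$, the
  keys above $z$ labeled $0$, and the keys below $z$ labeled $1$. By
  monotonicity, one of the last two groups is empty. Hence
  $|\Delta|\le\bigl||X|-k'\bigr|+1$, and $\E|\Delta|=\bigo(\sqrt k)$.

  Let $N$ be the number of keys that reach $K$ ordinary losses, or that reach $K$
  ordinary wins and have label $1$. These include all the retired keys and all
  the announced keys labeled $1$. There are at least $n-2k$ keys below $z$, and
  each of them has lost to a key not above $z$. Fix one such comparison for each,
  which leaves at most $B$ other comparisons. It follows that at most $B/(K-1)$
  keys lose $K$ times, and that at most $B/K$ keys above $z$ win $K$ times.
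  Every key labeled $1$ is above $z$ or in $\Delta$, so
  \[
    N\le\frac{2B}{K-1}+|\Delta|,\qquad\text{and thus}\qquad\E N=\bigo(k^{3/4}).
  \]

  \medskip\noindent\emph{Splits and wasted ties.}
  A special comparison changes neither the distribution of $X$ nor the state of
  a key that is not retired, so it does not change $\Psi$.

  Announcing a label that equals $1$ with conditional probability $p$ can only
  lower the weights. It thus decreases $\Psi$ by at most
  $2h(p)\le2p\lg n+4/n$ in expectation. There are at most $n$ announcements, and
  the expected sum of their values $p$ is the expected number of announced labels
  equal to $1$. Their total effect is therefore at most $2\,\E N\lg n+4$.

  At the end, each label other than $X_z$ is determined by whether its key is in
  $\Delta$. By subadditivity of entropy and Eq.~\eqref{eq:hsmall}, the expected
  final potential is at most $2(\E|\Delta|\lg n+3)$. Adding
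  Cor.~\ref{cor:step} over all ordinary comparisons, we obtain
  \begin{equation}
    \E[\#\text{splits}+\#\text{wasted ties}]
    \;\ge\;n\Lambda(k/n)-\bigo(k^{3/4}\log n).
    \label{eq:first}
  \end{equation}

  \medskip\noindent\emph{Useful ties and special comparisons.}
  We assign a comparison to each key $x\notin\Delta$ that never retires. Suppose
  $x$ is below $z$, so that its label is $0$. If $x$ ever loses to a key labeled
  $0$, we take the first such comparison, which is either special or a useful
  tie. Otherwise we take a comparison that $x$ lost to a key $y$ not above $z$.
  Then $y$ has label $1$, and so $y\in\Delta$. This comparison is either special
  or one of the at most $K$ ordinary wins of $y$. Keys above $z$ are treated
  symmetrically.

  No comparison is assigned twice. A special comparison involves a retired key,
  and one taken in the second case involves a key of $\Delta$. In the first case,
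  a useful tie goes to its loser if both labels are $0$, and to its winner if
  both are $1$. Therefore
  \begin{equation}
    \#\text{useful ties}+\#\text{special comparisons}
    \;\ge\;n-N-(K+1)|\Delta| ,
    \label{eq:second}
  \end{equation}
  and the right-hand side has expectation $n-\bigo(k^{3/4}\log n)$.

  Eqs.~\eqref{eq:first} and~\eqref{eq:second} count disjoint sets of
  comparisons, and no execution makes more than $T$ comparisons. The theorem
  follows.
\end{proof}

\section{Applications}
\label{sec:applications}

\subsection{Quantiles}
\label{sec:quantiles}

To compare Thm.~\ref{thm:main} with the bound of Bent and John, we need to
estimate $\Lambda-h$.

\begin{lemma}
  \label{lem:gap}
  We have $\Lambda(\alpha)\ge h(\alpha)+\frac3{10}\alpha$ for
  $0<\alpha\le\frac12$, and $\Lambda(\alpha)\ge h(\alpha)+\frac25\alpha$ for
  $0<\alpha\le\frac1{33}$.
\end{lemma}

\begin{proof}
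  On $[\frac13,\frac12]$ we use
  $h(\alpha)+\frac3{10}\alpha\le
  \alpha\lg\frac{25}{11}+(1-\alpha)\lg\frac{25}{14}+\frac3{10}\alpha$.
  This linear function is below $1.053$ at $\frac13$ and below $1.161$ at
  $\frac12$, whereas $\Lambda(\frac13)>1.058$ and $\Lambda(\frac12)=\frac76$.

  For the other intervals, write $\Lambda(t_j)=h(t_j)+c_jt_j$, where
  $c_j=h(t_j)/t_j-G_j$. For $j\ge1$ we have
  \[
    \frac{h(t_j)}{t_j}=j+\frac1{t_j}\lg\frac1{1-t_j}
      \ge j+\Bigl(1+\frac{t_j}2\Bigr)\lg e,
    \qquad
    G_j=j+\frac43-\frac9{10}\sum_{i=2}^jt_i .
  \]
  Direct evaluation gives $c_1>0.42$ and $c_2>0.45$. For $j\ge3$ we use
  Eq.~\eqref{eq:sum}, $\sum_{i>j}t_i\le2^{-j}$ and $t_j\ge\frac89\,2^{-j}$ to
  obtain $c_j\ge0.497-0.26\cdot2^{-j}$.

  Now let $j\ge1$, $a=t_{j+1}$, $b=t_j\le2a$ and $\alpha\in[a,b]$. We bound the
  amount by which each term of $h(\alpha)$ exceeds its chord over $[a,b]$. By
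  concavity, the chord of $-\alpha\lg\alpha$ lies above its chord over $[a,2a]$.
  With $\sigma=\alpha/a$, the excess of this term is thus at most
  $\alpha(2-2/\sigma-\lg\sigma)\le0.0861\alpha$, as the parenthesis is maximal at
  $\sigma=2\ln2$. The second derivative of $-(1-\alpha)\lg(1-\alpha)$ is at most
  $(\lg e)/(1-b)$ in absolute value, so its excess is at most
  \[
    \frac{\lg e}{2(1-b)}(\alpha-a)(b-\alpha)
    \;\le\;\frac{\lg e}{2(1-b)}\bigl(\sqrt b-\sqrt a\bigr)^2\alpha
    \;\le\;\frac{2^{-j}}{16}\,\alpha ,
  \]
  where we used $a\ge b/2$ and $b/(1-b)=2^{-j}$. Therefore
  \[
    \Lambda(\alpha)-h(\alpha)\;\ge\;
    \bigl(\min(c_j,c_{j+1})-0.0861-2^{-j}/16\bigr)\,\alpha .
  \]
  The coefficient exceeds $0.3$ for all $j\ge1$, and $0.4$ for all $j\ge5$.
  Finally, $t_5=\frac1{33}$.
\end{proof}

Together with Thm.~\ref{thm:main} and $n\,h(k/n)\ge\lg\binom nk$, this gives the
result announced.

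\begin{corollary}
  \label{cor:all}
  For all $1\le k\le n/2$,
  \[
    V_k(n)\;\ge\;n+\lg\binom nk+\frac3{10}\,k-\bigo(k^{3/4}\log n),
  \]
  and $\frac3{10}$ can be replaced by $\frac25$ if $k\le n/33$. In particular,
  $\liminf_n V_{\lceil\alpha n\rceil}(n)/n>1+h(\alpha)$ for every fixed
  $0<\alpha<1$.
\end{corollary}

For a specific quantile it is better to use $\Lambda$ directly. The following
table gives the coefficients of $n$ in the lower bounds, truncated to three
decimals. Thm.~\ref{thm:main} gives the largest of the three for all
$\alpha\le0.42$.

\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{l|cccccc}
  $\alpha=k/n$ & $1/10$ & $1/5$ & $1/4$ & $1/3$ & $2/5$ & $1/2$\\ \hline
  Bent and John~\cite{BJ85} & 1.468 & 1.721 & 1.811 & 1.918 & 1.970 & 2.000\\
  Qin and Sun~\cite{QS26}, padded
    & 1.264 & 1.528 & 1.660 & 1.880 & 2.056 & {\bf 2.320}\\
  Thm.~\ref{thm:main}
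    & {\bf 1.512} & {\bf 1.813} & {\bf 1.905} & {\bf 2.058} & {\bf 2.101} & 2.166
\end{tabular}
\end{center}

\subsection{Small Ranks}
\label{sec:small}

The error term of Thm.~\ref{thm:main} is $o(k)$ whenever $k=\omega(\log^4n)$, so
the gain persists for sublinear ranks. For these we have
$\lg\binom nk=k\lg\frac nk+k\lg e-o(k)$, and the Bent--John bound reads
$n+k\lg\frac nk+(1.442\ldots-o(1))k$. Cor.~\ref{cor:all} improves its last term.

\begin{corollary}
  If $k=\omega(\log^4n)$ and $k=o(n)$, then
  $V_k(n)\ge n+k\lg\frac nk+1.84\,k$ for all large enough $n$.
\end{corollary}

\subsection{Partitioning}
\label{sec:partition}

Many applications need only the set of the $k$ largest keys, and not the
smallest key of that set. This relaxation does not affect our bounds.

\begin{corollary}
  The bounds of Thm.~\ref{thm:main} and Cor.~\ref{cor:all} hold for any
  deterministic comparison algorithm that finds the set of the $k$ largest keys.
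\end{corollary}

\begin{proof}
  As before, we may assume that the worst-case cost is $T=n+\bigo(k\log n)$. At
  the end of an execution, suppose that the upper set has $a$ minimal keys and
  the lower set has $b$ maximal keys. Each of the former must have beaten each of
  the latter directly. Every other upper key has beaten an upper key, and every
  other lower key has lost to a lower key. Hence
  $T\ge ab+n-a-b=n-1+(a-1)(b-1)$, and so $\min(a,b)=\bigo(\sqrt{k\log n})$.

  With $\min(a,b)-1$ further comparisons we find either the $k$th or the
  $(k+1)$th largest key. This is a $k$-selector, and its extra cost is absorbed
  by the error term.
\end{proof}

\section{Conclusion}
\label{sec:conclusion}

The bound of Bent and John charges a selection algorithm for certifying its
answer and for encoding it. We have shown that, for every rank from
$\omega(\log^4n)$ to $n/2$, a deterministic algorithm pays $\Omega(k)$ more. In
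particular, the sum of those two costs is not the right answer for any fixed
quantile.

We have not determined the true cost for any quantile, and our constants are not
optimal. At the median our potential gives $13n/6$, which is below the bound of
Qin and Sun. Our weights depend only on the score and the state of each key,
which keeps the verification short, but ignores what a comparison reveals about
the earlier opponents of its two keys. It would be interesting to combine them
with the treatment of small components in~\cite{QS26}, and to find the exact
coefficient of $k$ for small quantiles.

\begin{thebibliography}{10}

\bibitem{BJ85}
S.~W. Bent and J.~W. John.
\newblock Finding the median requires $2n$ comparisons.
\newblock In {\em Proc. 17th STOC}, pages 213--216, 1985.

\bibitem{BFPRT73}
M.~Blum, R.~W. Floyd, V.~Pratt, R.~L. Rivest, and R.~E. Tarjan.
\newblock Time bounds for selection.
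\newblock {\em J. Comput. Syst. Sci.}, 7(4):448--461, 1973.

\bibitem{DHUZ01}
D.~Dor, J.~H{\aa}stad, S.~Ulfberg, and U.~Zwick.
\newblock On lower bounds for selecting the median.
\newblock {\em SIAM J. Discrete Math.}, 14(3):299--311, 2001.

\bibitem{DZ96}
D.~Dor and U.~Zwick.
\newblock Finding the $\alpha n$-th largest element.
\newblock {\em Combinatorica}, 16(1):41--58, 1996.

\bibitem{DZ99}
D.~Dor and U.~Zwick.
\newblock Selecting the median.
\newblock {\em SIAM J. Comput.}, 28(5):1722--1758, 1999.

\bibitem{DZ01}
D.~Dor and U.~Zwick.
\newblock Median selection requires $(2+\varepsilon)n$ comparisons.
\newblock {\em SIAM J. Discrete Math.}, 14(3):312--325, 2001.

\bibitem{FKG71}
C.~M. Fortuin, P.~W. Kasteleyn, and J.~Ginibre.
\newblock Correlation inequalities on some partially ordered sets.
\newblock {\em Comm. Math. Phys.}, 22:89--103, 1971.

\bibitem{FG79}
F.~Fussenegger and H.~N. Gabow.
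\newblock A counting approach to lower bounds for selection problems.
\newblock {\em J. ACM}, 26(2):227--238, 1979.

\bibitem{Joh88}
J.~W. John.
\newblock A new lower bound for the set-partitioning problem.
\newblock {\em SIAM J. Comput.}, 17(4):640--647, 1988.

\bibitem{Kir81}
D.~G. Kirkpatrick.
\newblock A unified lower bound for selection and set partitioning problems.
\newblock {\em J. ACM}, 28(1):150--165, 1981.

\bibitem{Knu98}
D.~E. Knuth.
\newblock {\em The Art of Computer Programming, Volume 3: Sorting and
  Searching}.
\newblock Addison-Wesley, 2nd edition, 1998.

\bibitem{Pat96}
M.~Paterson.
\newblock Progress in selection.
\newblock In {\em Proc. 5th SWAT}, LNCS 1097, pages 368--379, 1996.

\bibitem{Pug26}
W.~Pugh.
\newblock Improved bounds on selecting the $i$-th largest of $n$ elements for
  $n\le32$.
\newblock arXiv:2612.49678, 2026.

\bibitem{QS26}
C.~Qin and X.~Sun.
\newblock Improved worst-case comparison bounds for deterministic median
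  selection.
\newblock arXiv:2612.41261, 2026.

\bibitem{SPP76}
A.~Sch\"onhage, M.~Paterson, and N.~Pippenger.
\newblock Finding the median.
\newblock {\em J. Comput. Syst. Sci.}, 13(2):184--199, 1976.

\bibitem{TS26}
J.~Tang and X.~Sun.
\newblock Saving comparisons with extra keys: Refuting {F}rances {Y}ao's
  selection conjecture.
\newblock arXiv:2612.27009, 2026.

\end{thebibliography}
\end{document}
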